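\documentclass[11pt,letterpaper,reqno]{amsart}

\usepackage{amssymb,amsmath,amsthm}
\usepackage{enumitem}
\usepackage[T1]{fontenc}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{ques}[thm]{Question}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\re}{\operatorname{Re}}

\begin{document}

\title[Deficiencies of entire functions of finite order]
{The Critical Exponent in Nevanlinna's Inverse Problem for Entire Functions of Finite Order}
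\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $B(t)$ be the universal integral means spectrum of conformal maps, and let $\alpha_*$ be the root of $B(1+\alpha)=2\alpha$. Known bounds give $0.129<\alpha_*<0.316$. We prove that the deficiencies of an entire function of finite lower order are $\alpha$-summable for every $\alpha>\alpha_*$. Conversely, every infinite positive sequence that has sum less than $1$ and is $\alpha$-summable for some $\alpha<\alpha_*$ is the exact sequence of deficiencies, at arbitrarily assigned finite values, of an entire function of finite order. This solves the inverse problem for such functions away from the critical exponent. Earlier examples had deficiencies decreasing geometrically.
\end{abstract}

\maketitle

\section{Introduction}

Let $f$ be a nonconstant entire function. The deficiency of a value $a\in\CC$ is
\[
\delta(a,f)=\liminf_{r\to\infty}\frac{m(r,a;f)}{T(r,f)},
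\]
and Nevanlinna's defect relation states that $\sum_{a\in\CC}\delta(a,f)\leq1$; see \cite{GO08}.

Our starting point is the recent counterexample of He and Zhang \cite{HZ26} to Nevanlinna's half-plane problem; see also \cite{EKS26,TCH26}. Nevanlinna \cite{Nev25} had proved a defect relation in a half-plane for meromorphic functions of finite order, and the counterexample shows that it fails without a growth restriction. One is led to ask exactly what finite order imposes on deficiencies. In a half-plane it imposes the defect relation and no further rate of decay (Proposition~\ref{prop:half-plane}). In the plane it imposes more. How much more is known for meromorphic functions, but for entire functions this is an old open problem; see the survey \cite{EL08}.

\begin{ques}\label{ques:inverse}
Which infinite sequences occur as the deficiencies of an entire function of finite order? In particular, how slowly can such a sequence tend to zero?
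\end{ques}

The main earlier results are the following.

\begin{itemize}
\item
In 1946, Pfluger \cite{Pfl46} showed that an entire function of finite order with $\sum_{a\in\CC}\delta(a,f)=1$ has only finitely many deficient values.

\item
In 1962, Fuchs and Hayman \cite{FH62} proved that the defect relation is the only restriction for entire functions of unrestricted growth. Drasin \cite{Dra77} settled the meromorphic case in 1977.

\item
In 1966, Arakelyan \cite{Ara66} constructed entire functions of every order $\rho>1/2$ with infinitely many deficient values. He conjectured that the deficiencies $\delta_n$ of an entire function of finite order satisfy $\sum1/\log(e/\delta_n)<\infty$.

\item
In 1972, Weitsman \cite{Wei72} proved that $\sum\delta_n^{1/3}<\infty$ for meromorphic functions of finite lower order. In 1986, Eremenko \cite{Ere86} showed that this condition, together with $0<\delta_n<1$ and $\sum\delta_n<2$, is sufficient for the existence of a meromorphic function of finite order with these deficiencies.

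\item
In 1988, Lewis and Wu \cite{LW88} showed that for entire functions the exponent $1/3$ can be lowered by a very small absolute constant.

\item
In 1992, Eremenko \cite{Ere92} disproved Arakelyan's conjecture by an example with $\delta_n>c^n$ for some $c\in(0,1)$. We know of no example with slower decay.
\end{itemize}

We show that power decay does occur, and we identify the critical power. Let $\Sigma$ be the class of univalent functions $\phi(\zeta)=\zeta+b_0+b_1\zeta^{-1}+\cdots$ in $|\zeta|>1$. The \emph{universal integral means spectrum} is
\begin{equation}\label{eq:spectrum}
B(t)=\limsup_{x\downarrow0}\frac{\log I_t(x)}{\log(1/x)},
\qquad
I_t(x)=\sup_{\phi\in\Sigma}\int_0^{2\pi}|\phi'(e^{x+i\theta})|^t\dd\theta.
\end{equation}
By Lemma~\ref{lem:spectrum}, the equation
\begin{equation}\label{eq:critical}
B(1+\alpha)=2\alpha
\end{equation}
has exactly one root $\alpha_*$ in $[0,1]$, and $0.129<\alpha_*<0.316$.

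\begin{thm}\label{thm:upper}
If $f$ is a nonconstant entire function of finite lower order and $\alpha>\alpha_*$, then
\[
\sum_{a\in\CC}\delta(a,f)^\alpha<\infty.
\]
The sum is bounded in terms of $\alpha$ and the lower order.
\end{thm}

\begin{thm}\label{thm:inverse}
Let $a_1,a_2,\ldots$ be distinct complex numbers, and let $\delta_n>0$ satisfy $\sum\delta_n^\alpha<\infty$ for some $0<\alpha<\alpha_*$.
\begin{enumerate}[label=\textup{(\alph*)},leftmargin=2.4em]
\item If $\sum\delta_n<1$, there is an entire function $f$ of finite order with $\delta(a_n,f)=\delta_n$ for all $n$.
\item For every $\rho\in(1/2,\infty)$ there are $c>0$ and an entire function $f$ of order $\rho$ with $\delta(a_n,f)=c\,\delta_n$ for all $n$.
\end{enumerate}
In both cases $f$ has no other finite deficient values.
\end{thm}

The condition $\sum\delta_n<1$ is necessary by Pfluger's theorem. Thus Question~\ref{ques:inverse} is answered for every sequence whose exponent of convergence differs from $\alpha_*$. For example, $\delta_n=\frac12n^{-8}$ occurs and $\delta_n=\frac12n^{-3.1}$ does not. We do not decide the borderline case, and the numerical value of $\alpha_*$ depends on the function $B$, which is not known explicitly.

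\medskip
\noindent\textbf{Sketch of the proofs.}
After rescaling, $\log|f|/T(r,f)$ becomes a subharmonic function, and each deficient value owns a family of disks on which $f$ is exponentially close to it. Suppose there are $N$ disks, each of radius $\eps$ and harmonic measure $\omega$. A deficient value must be approached on every circle, so it needs about $1/\eps$ disks, and it receives deficiency about $\eps\omega$. The sum of the $\alpha$th powers of the deficiencies is then about $N\eps^{1+\alpha}\omega^\alpha$. For disks along the boundary of a simply connected domain, the largest possible size of this quantity is about $\omega^{2\alpha-B(1+\alpha)}$, which explains \eqref{eq:critical}.

For Theorem~\ref{thm:upper} we must handle arbitrary families of disks. A quasiconformal deformation and the maximum principle reduce them to the simply connected case. The deformation is the wringing of Branner and Hubbard \cite{BH88}. Arguments of this kind were used for lemniscates by Eremenko and Hayman \cite{EH99}, and for Julia sets by Binder, Makarov, and Smirnov \cite{BMS03}. A reduction of the universal spectrum for general domains to polynomial Julia sets is attributed to Binder and Jones in \cite{BS05}; we do not use it. The paper \cite{BS05} relates $B(1)$ to Littlewood's problem on spherical derivatives of polynomials, which Lewis and Wu had treated together with Arakelyan's.

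For Theorem~\ref{thm:inverse} we extract disks from a nearly extremal conformal map and rearrange them, with only logarithmic losses, so that they cross every circle. We then iterate the pattern, in the spirit of the fractal approximation of \cite{CJ92,Mak99}. The construction in \cite{Ere92} is also self-similar; the gain here is that each generation serves exponentially many values. As in \cite{HZ26}, the refinements occupy disjoint regions and are controlled by domain monotonicity.

\medskip
\noindent\textbf{Notation.}
We write $D(z,r)$ for an open disk, $\DD=D(0,1)$, and $kD$ for the disk concentric with $D$ and $k$ times as large. Put $x^\pm=\max(\pm x,0)$. The Green function of a compact set has its pole at $\infty$ and is extended by zero. The letters $c,C$ denote positive constants, which may change from line to line. In Sections~\ref{sec:continua}--\ref{sec:configurations} they depend only on the fixed exponents.

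Let $\cM(r,v)$ be the mean of $v$ over $|z|=r$. We use the following standard facts \cite[Section~3.2]{Hor94}. A sequence of subharmonic functions $v_k$ in a disk centered at $0$, locally uniformly bounded above, either tends to $-\infty$ or has a subsequence converging in $L^1_{\mathrm{loc}}$ to a subharmonic function $v$. Along such a subsequence, $\cM(r,v_k)\to\cM(r,v)$ and $\cM(r,v_k^+)\to\cM(r,v^+)$ locally uniformly for $r>0$.

\medskip
\noindent\textbf{Organization of the paper.}
Section~\ref{sec:continua} treats Green functions of continua, and Section~\ref{sec:packing} removes the connectivity assumption. Section~\ref{sec:configurations} constructs the basic pattern of disks. Section~\ref{sec:strip} turns it into a subharmonic function, and Section~\ref{sec:entire} passes to entire functions. Both theorems are proved in Section~\ref{sec:main-proof}. Section~\ref{sec:further-remarks} returns to the half-plane.

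\section{Integral means and Green functions of continua}\label{sec:continua}

We quote the estimates
\begin{equation}\label{eq:B1}
0.23<B(1)\leq0.46
\end{equation}
of Beliaev and Smirnov \cite{BS10} and of Hedenmalm and Shimorin \cite{HS05}. The spectrum is often defined for bounded univalent functions in $\DD$, with the supremum taken after the limit. This gives the same function; see \cite{CJ92} for $t=1$ and \cite{Mak99} in general. We use \eqref{eq:B1} only to locate $\alpha_*$. All other arguments work directly with \eqref{eq:spectrum}.

\begin{lem}\label{lem:spectrum}
The function $B(1+\alpha)-2\alpha$ is strictly decreasing on $[0,1]$. It has a zero $\alpha_*$, and
\[
0.129<\frac{B(1)}{2-B(1)}\leq\alpha_*\leq\frac{B(1)}{1+B(1)}<0.316.
\]
\end{lem}

\begin{proof}
By H\"older's inequality $B$ is convex, and $B(0)=0$. The area theorem gives $I_2(x)\leq C/x$ and $|\phi'(e^{x+i\theta})|\leq C/x$ for $x\leq1$. Hence $B(2)\leq1$ and $B(t+h)\leq B(t)+h$ for $h\geq0$, which proves the monotonicity. Convexity gives continuity on $(0,2)$ and
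\[
(1+\alpha)B(1)\leq B(1+\alpha)\leq(1-\alpha)B(1)+\alpha.
\]
The remaining assertions follow from this and \eqref{eq:B1}.
\end{proof}

In the rest of this section and in the next, we assume that
\begin{equation}\label{eq:tq}
1<t<2,\qquad q>\max\{0,B(t)-t+1\}.
\end{equation}
The following lemma is a quantitative form of the relation between integral means and packings studied in \cite{Mak99}.

\begin{lem}\label{lem:continuum}
Let $E\subset\overline{D(0,8)}$ be a continuum with connected complement and with capacity in $[2,4]$, and let $g$ be its Green function. Let $0<\omega\leq1/2$ and $0<\rho_j\leq4$. Suppose that the disks $D(w_j,\rho_j/4)$ are disjoint and contained in $E$, and that $g\geq\omega$ at some point of each $\overline{D(w_j,3\rho_j)}$. Then
\[
\sum_j\rho_j^t\leq C\omega^{-q}.
\]
\end{lem}

\begin{proof}
Put $\Lambda=\log(1/\omega)$ and $d(z)=\operatorname{dist}(z,E)$. Note that $g\leq C$ on $D(0,40)$.

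Fix $j$, and let $\mu(\varrho)$ be the maximum of $g$ on $\overline{D(w_j,\varrho)}$. We have $\mu(3\rho_j)\geq\omega$ and $\mu(4\rho_j)\leq C$. Divide $[3\rho_j,4\rho_j]$ into $\lceil C\Lambda\rceil\geq4$ intervals of equal length $\Delta$. On one of them, $\mu(\varrho+\Delta)\leq2\mu(\varrho)$. If $p_j$ is a point where $\mu(\varrho)$ is attained, then $g\leq2g(p_j)$ on $D(p_j,\Delta)$. Since $E$ is connected and $\operatorname{diam}E\geq4>2\Delta$, Beurling's projection theorem gives
\[
g(p_j)\leq C\bigl(d(p_j)/\Delta\bigr)^{1/2}g(p_j).
\]
Consequently,
\[
c\rho_j/\Lambda\leq d(p_j)\leq4\rho_j,\qquad g(p_j)\geq\omega.
\]

Let $W_j=D(p_j,d(p_j)/2)$. Then $W_j\subset D(0,40)$, and $g\geq\omega/3$ on $W_j$ by Harnack's inequality. If $z\in W_j$, then $|z-w_j|\leq6\rho_j$ and $d(z)/6\leq\rho_j\leq C\Lambda d(z)$. The disks $D(w_j,\rho_j/4)$ are disjoint, so for a given $z$ each dyadic range of $\rho_j$ contains boundedly many such $j$. Thus no point lies in more than $C\Lambda$ of the $W_j$, and
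\[
\sum_j\rho_j^t\leq C\Lambda^t\sum_j\int_{W_j}d^{\,t-2}\dd A
\leq C\Lambda^{t+1}\int_{\{\omega/3\leq g\leq C\}}d^{\,t-2}\dd A.
\]
Parametrize $\CC\setminus E$ by $z=\operatorname{cap}(E)\,\phi(e^{x+i\theta})$ with $\phi\in\Sigma$, so that $g(z)=x$. By Koebe's theorem, $d(z)$ is comparable to $x|\phi'(e^{x+i\theta})|$ for $x\leq C$. Choose $q'<q$ still satisfying \eqref{eq:tq}. Then $I_t(x)\leq Cx^{1-t-q'}$ for $x\leq C$, so the last integral is at most
\[
C\int_{\omega/3}^Cx^{t-2}I_t(x)\dd x\leq C\omega^{-q'}.
\]
Since $\Lambda^{t+1}\leq C\omega^{q'-q}$, the lemma follows.
\end{proof}

\section{A packing inequality for subharmonic functions}\label{sec:packing}

We next show that a disconnected family of disks obeys the same bound.

\begin{lem}\label{lem:wring}
Let $K\subset\DD$ be the union of $N$ disjoint closed disks $\overline{D(z_j,r)}$, and let $G$ be its Green function. Suppose that the outer normal derivative of $G$ is at least $2b/r$ everywhere on $\partial K$, where $b>0$. Then
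\[
2Nb\leq1\qquad\text{and}\qquad Nr^t\leq Cb^{-q}.
\]
\end{lem}

\begin{proof}
The Riesz measure of $G$ is a probability measure, and it gives mass at least $2b$ to each circle. This is the first inequality.

Put $H=\max_{|z|=2}G$. We have $G(z)=\gamma+\int\log|z-w|\dd\nu(w)$, where $\nu$ is a probability measure on $K$. Hence $H\leq\gamma+\log3$ and
\[
\overline{D(0,2)}\subset\{G\leq H\}\subset\overline{D(0,4)}.
\]
Every component of $\{G\leq H\}$ meets $K$, by the minimum principle. So this set is a continuum. Its complement is connected, and its capacity lies in $[2,4]$.

For $\re s>0$, define a Beltrami coefficient by
\[
\mu_s=\frac{s-1}{s+1}\,\frac{\overline{\partial G}}{\partial G}
\quad\text{on }\{0<G<H\},
\qquad
\mu_s=0\quad\text{elsewhere}.
\]
Let $\psi_s(z)=z+O(1/z)$ be the quasiconformal homeomorphism of $\CC$ with this coefficient. It depends holomorphically on $s$ \cite{AB60}, and $\psi_1$ is the identity. It is conformal in the disks $D_j=D(z_j,r)$ and in $\{G>H\}$. Put
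\[
w_j=\psi_s(z_j),\qquad \rho_j=r|\psi_s'(z_j)|,\qquad E=\psi_s(\{G\leq H\}).
\]
The continuum $E$ has the same capacity as $\{G\leq H\}$. Since $\psi_s$ is univalent in $|z|>4$, it lies in $\overline{D(0,8)}$ and has area at most $16\pi$. In particular, $\rho_j\leq4$. Thus $\sum\rho_j^t$ is a bounded subharmonic function of $s$, equal to $Nr^t$ at $s=1$. By the Phragm\'en--Lindel\"of principle, it suffices to prove that
\begin{equation}\label{eq:on-line}
\sum_j\rho_j^t\leq Cb^{-q}
\qquad\text{when }\re s=\sigma:=\min\{1/2,\,b/(10H)\}.
\end{equation}

Fix such an $s$. Let $\Phi\colon\RR\to\CC$ be continuous and piecewise linear, with $\Phi(0)=0$, slope $s$ on $[0,H]$, and slope $1$ elsewhere. Define
\[
u=\begin{cases}
G&\text{outside }\bigcup D_j,\\
b\log(|z-z_j|/r)&\text{in }D_j,
\end{cases}
\qquad
u_s=\re\Phi\circ u\circ\psi_s^{-1}.
\]
We claim that $u_s$ is subharmonic in $\CC$. This is clear in each $\psi_s(D_j)$. Continue $G$ harmonically across $\partial K$ by reflection. Near a noncritical point outside $\bigcup D_j$, choose a harmonic conjugate $G^*$. The map $\Phi(G)+iG^*$ is locally quasiconformal with Beltrami coefficient $\mu_s$. Therefore its composition with $\psi_s^{-1}$ is holomorphic, and
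\[
h=\re\Phi\circ G\circ\psi_s^{-1}
\]
is harmonic. The finitely many critical points are removable by continuity. Outside $\bigcup\psi_s(D_j)$ we have $u_s=h$. Just inside $\partial D_j$, the hypothesis on the normal derivative gives $u\geq G$, so that $u_s\geq h$ at the image points. Hence the sub-mean inequality also holds on $\psi_s(\partial D_j)$, and the claim follows.

The Riesz measure of $u_s$ has an atom of mass $b$ at $w_j$. By the Schwarz lemma there is a point $p_j\in\psi_s(\partial D_j)$ with $|p_j-w_j|\leq\rho_j$, and $u_s(p_j)=0$. Jensen's formula on the circle $|w-p_j|=2\rho_j$ shows that $u_s\geq b\log2$ somewhere in $\overline{D(w_j,3\rho_j)}$. The Green function of $E$ is $(u_s-\sigma H)^+$, so it is at least $b/2$ at that point. By Koebe's theorem, the disks $D(w_j,\rho_j/4)\subset\psi_s(D_j)$ are disjoint and lie in $E$. Lemma~\ref{lem:continuum} now gives \eqref{eq:on-line}.
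\end{proof}

\begin{prop}\label{prop:packing}
Assume \eqref{eq:tq}. Let $U$ be subharmonic near $\overline{D(0,10)}$, with $0\leq U\leq1$ on this disk. If $D_j=D(z_j,r_j)\subset\DD$ are disjoint disks on which $U=0$, then
\[
\sum_jr_j^t\Bigl(\sup_{9D_j}U\Bigr)^q\leq C.
\]
\end{prop}

\begin{proof}
Choose $q'<q$ satisfying \eqref{eq:tq}. For $r,\omega\in\{1,\frac12,\frac14,\ldots\}$, let $N(r,\omega)$ count the indices with $2r\leq r_j<4r$ and $\omega\leq\sup_{9D_j}U<2\omega$. A fixed proportion of these have centers at mutual distances at least $200r$. Let $K$ be the union of the corresponding disks $\overline{D(z_j,r)}$, and let $G$ be its Green function. Since $G\geq\log|z|$, the maximum principle gives $U\leq G$ in $D(0,10)$.

For a selected index, $G$ is positive and harmonic in $r<|z-z_j|<100r$, and its maximum on $|z-z_j|=36r$ is at least $\omega$. By Harnack's inequality, $G\geq c\omega$ on that circle. Comparison with a multiple of $\log(|z-z_j|/r)$ shows that the normal derivative on $\partial K$ is at least $c\omega/r$. Lemma~\ref{lem:wring}, applied with $q'$, gives
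\[
N(r,\omega)\leq C/\omega,\qquad N(r,\omega)r^t\leq C\omega^{-q'}.
\]
Use the first bound for $r\leq\omega$ and the second for $r>\omega$. The sum in the proposition is then at most
\[
C\sum_\omega\omega^q\bigl(\omega^{t-1}+\omega^{-q'}\log(e/\omega)\bigr)<\infty.\qedhere
\]
\end{proof}

\section{Configurations of disks}\label{sec:configurations}

Let $\cF$ be a finite family of closed disks of radius $\eps$ such that the disks $3D$, $D\in\cF$, are disjoint and lie in $\DD$. Let $h_\cF$ be the harmonic measure of the circle $|z|=3$ in $3\DD\setminus\bigcup\cF$, extended by zero to the disks. We call $\cF$ an \emph{$(\eps,\omega)$-configuration} if $h_\cF\geq\omega$ on every circle $\partial(3D)$, $D\in\cF$.

A subfamily is a \emph{layer} if the projections to the real axis of its disks $\frac12D$ cover $[-\frac12,\frac12]$. A configuration is \emph{$M$-fold} if it contains $M$ disjoint layers. To \emph{insert} a configuration $\cG$ in the disk $\overline{D(z_0,\eps)}$ means to replace that disk by the family $z_0+\eps\cG$.

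\begin{lem}\label{lem:insert}
Inserting an $(\eps',\omega')$-configuration $\cG_D$ in each disk $D$ of an $(\eps,\omega)$-configuration $\cF$ produces an $(\eps\eps',\omega\omega')$-configuration. If $\cF$ is $M$-fold and all the $\cG_D$ equal one $M'$-fold configuration, the result is $MM'$-fold.
\end{lem}

\begin{proof}
Let $h$ be the new harmonic measure. By monotonicity, $h\geq h_\cF\geq\omega$ on $\partial(3D)$. If $z_0$ is the center of $D$, the minimum principle gives $h(z)\geq\omega\,h_{\cG_D}((z-z_0)/\eps)$ in $3D$. This proves the first assertion. A layer inserted in every disk of a layer is again a layer, which proves the second.
\end{proof}

For the rest of this section, fix $0<\alpha<\alpha_*$ and put $t=1+\alpha$. Choose $\kappa>0$ with $B(t)>2\alpha+3\kappa$.

\begin{lem}\label{lem:extract}
For arbitrarily small $\omega>0$ there are $\eps>0$ and points $z_1,\ldots,z_N$ in $\overline{D(0,1/10)}$ with the following properties.
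\begin{enumerate}[label=\textup{(\roman*)},leftmargin=2.4em]
\item $N\eps^{1+\alpha}\omega^\alpha\geq\omega^{-\kappa}$ and $c\omega\leq\eps\leq\omega^\alpha$.
\item Every disk of radius $s\geq\eps$ contains at most $CsN$ of the points.
\item After any rotation about $0$, followed by any translation of length at most $3/4$, the disks $\overline{D(z_j,\eps)}$ form an $(\eps,c\omega)$-configuration.
\end{enumerate}
\end{lem}

\begin{proof}
For arbitrarily small $\omega$ there is $\phi\in\Sigma$, with $b_0=0$, such that
\[
\int_0^{2\pi}|\phi'(e^{\omega+i\theta})|^t\dd\theta\geq\omega^{-2\alpha-3\kappa}.
\]
Let $G$ be the Green function of the set omitted by $\phi$, and put $\varphi(\xi)=\phi(e^\xi)$, so that $G(\varphi(\xi))=\re\xi$. With $n=\lceil1/\omega\rceil$, set
\[
\xi_j=\omega+2\pi ij/n,\qquad z_j=\varphi(\xi_j),\qquad \eps_j=\omega|\varphi'(\xi_j)|,\qquad1\leq j\leq n.
\]
Koebe's distortion theorem gives $|z_j|,\eps_j\leq C$ and $\sum\eps_j^t\geq c\omega^{-\alpha-3\kappa}$. The terms with $\eps_j<\omega$ contribute at most $2$. Sorting the others into $O(\log(1/\omega))$ dyadic ranges, we find $\eta\geq\omega$ and $N_0$ indices with $\eta\leq\eps_j<2\eta$ and
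\begin{equation}\label{eq:merit}
N_0\eta^t\geq\omega^{-\alpha-2\kappa}.
\end{equation}

For these indices, Koebe's theorem applied in $D(\xi_j,\omega/2)$ shows that the disks $D(z_j,\eta/8)$ are disjoint and that the subharmonic function $g=(G-2\omega)^+$ vanishes on them. On the other hand, $g=\omega$ at $\varphi(\xi_j+2\omega)$, and this point is within $C_0\eta$ of $z_j$, where $C_0\geq1$ is an absolute constant. Retain $N_1\geq cN_0$ of the points at mutual distances at least $10C_0\eta$.

Among closed disks of radius $R\geq\eta$, choose one that maximizes $N/R$, where $N$ is the number of retained points in the disk. All the points lie in a disk of bounded radius, so $N/R\geq cN_1$ and $R\leq C$. Discard the points outside the chosen disk, map that disk onto $\overline{D(0,1/10)}$ by a similarity, and put $\eps=\eta/(100R)$. Then $\eps\geq c\omega$, and maximality gives (ii). Moreover,
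\[
N\eps^t\geq cN_1R^{1-t}\eta^t\geq cN_0\eta^t,
\]
so \eqref{eq:merit} gives the first inequality in (i) for small $\omega$. Disjointness gives $N\eps^2\leq1$, whence $\eps\leq\eps^{2-t}\leq\omega^\alpha$.

In the new coordinate, $g\leq C$ on $D(0,4)$, and $g$ vanishes on $\overline{D(z_j,\eps)}$. It attains the value $\omega$ within distance $10C_0\eps$ of $z_j$, and the points $z_j$ are at least $100C_0\eps$ apart. Move the disks and $g$ by a motion as in (iii), and let $h$ be the resulting harmonic measure. The maximum principle gives $h\geq g/C$ in $3\DD$. Harnack's inequality in the annulus $\eps<|z-z_j|<50C_0\eps$ then gives $h\geq c\omega$ on $|z-z_j|=3\eps$.
\end{proof}

These disks need not meet every vertical line. The next proposition repairs this at a negligible cost.

\begin{prop}\label{prop:pattern}
There is an $(M+1)$-fold $(\eps,\omega)$-configuration with $M\geq2$ and $M(\eps\omega)^\alpha\geq1$.
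\end{prop}

\begin{proof}
Take the data of Lemma~\ref{lem:extract} with $\omega$ small, and put $\Lambda=\log(1/\omega)$.

We first choose a direction by Kaufman's averaging argument \cite{Kau68}. Under a uniformly random rotation, the real parts of $z_i$ and $z_j$ differ by at most $\eps/2$ with probability at most $C\eps/\max(\eps,|z_i-z_j|)$. By (ii), the sum of these probabilities over $j$ receives at most $C\eps N$ from each of $O(\Lambda)$ dyadic shells about $z_i$. Divide the plane into half-open vertical columns $I$ of width $\eps/2$, and let $n(I)$ count the points in $I$. For a suitable rotation,
\[
\sum_In(I)^2\leq C\eps N^2\Lambda.
\]
Call $I$ \emph{rich} if $n(I)\geq\eps N/2$. At most $1/\eps$ columns are occupied, so the rich ones contain at least $N/2$ points. By the Cauchy--Schwarz inequality, there are at least $c/(\eps\Lambda)$ rich columns.

Next, let $\eps_0=1/400$ and consider the disks of radius $\eps_0$ with centers
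\[
j\eps_0+i\bigl(7\eps_0(j\bmod7)-m/4\bigr),\qquad|j|\leq200,\quad m=0,1.
\]
They form a $2$-fold $(\eps_0,\omega_0)$-configuration for some absolute $\omega_0>0$. Iterating it by Lemma~\ref{lem:insert}, we obtain a $J$-fold $(\eps_1,\omega_1)$-configuration $\cF$ with
\[
\Lambda^3\leq J\leq2\Lambda^3,\qquad\eps_1,\omega_1\geq\Lambda^{-C}.
\]
Fix a grid of columns of width $\eps_1\eps/2$. In each disk of $\cF$, insert a horizontal translate of the rotated family $\{\overline{D(z_j,\eps)}\}$. Choose the translations independently and uniformly among those of length at most $3/4$ for which the inserted columns are columns of the grid. There are at most $C/\eps$ choices in each disk. By Lemmas~\ref{lem:insert} and \ref{lem:extract}, every outcome is an $(\eps_1\eps,c\omega_1\omega)$-configuration.

Let $I$ be a grid column meeting $[-\frac12,\frac12]$. It meets $\frac12D$ for at least $J$ disks $D\in\cF$. In such a disk, each rich column is carried onto $I$ by an admissible translation, because $\frac12+\frac1{10}+\eps<\frac34$. So this disk supplies $I$ with a rich column with probability at least $c/\Lambda$. At most $\omega^{-2}$ grid columns meet $[-\frac12,\frac12]$, and
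\[
\omega^{-2}(1-c/\Lambda)^J<1
\]
for small $\omega$. Hence, for some outcome, each of these columns contains at least $M'=\lceil\eps N/2\rceil$ centers.

The projection of $\frac12D$ covers the base of the column containing the center of $D$. Taking one disk from each column therefore gives a layer, and the configuration is $M'$-fold. Finally, by (i),
\[
M'(\eps_1\eps\cdot c\omega_1\omega)^\alpha\geq c\Lambda^{-C}\omega^{-\kappa}\geq3
\]
for small $\omega$. Take $M=M'-1$ and rename the parameters.
\end{proof}

\section{A subharmonic function in a strip}\label{sec:strip}

We now work in the variable $\zeta=x+iy$. It will later be a multiple of $\log z$, so vertical lines will correspond to circles.

\begin{prop}\label{prop:strip}
Let $0<\alpha<\alpha_*$ and $0<a\leq1/2$. There exist $\ell,c>0$, a subharmonic function $v$ in $|y|<\pi+a$, and disjoint families $\cD_1,\cD_2,\ldots$ of closed disks with the following properties.
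\begin{enumerate}[label=\textup{(\roman*)},leftmargin=2.4em]
\item $v(\zeta+\ell)=e^\ell v(\zeta)$ and $|v|\leq e^x$. For $|y|\geq2a$ we have $v=e^x\sin(|y|-a)$.
\item Each $\cD_n$ consists of finitely many disks and their translates by $\ell\ZZ$. The disks $3D$, $D\in\bigcup_n\cD_n$, are disjoint and lie in $|y|<a$.
\item The set $\{v<0\}$ is the union of the interiors of all these disks, and $v\neq0$ almost everywhere.
\item For all $n$ and $x$,
\[
\int v^-(x+iy)\,\one_{\bigcup\cD_n}(x+iy)\dd y\geq c\,e^xn^{-1/\alpha}.
\]
\end{enumerate}
\end{prop}

\begin{proof}
Take the configuration $\cF$ of Proposition~\ref{prop:pattern}, with layers numbered $0,\ldots,M$, and discard the disks outside these layers. This only increases $h_\cF$.

Put $r_0=a/50$ and $\ell=7r_0$. The disks of generation $0$ have radius $r_0$ and centers $jr_0+7ir_0(j\bmod7)$, $j\in\ZZ$. Their triples are disjoint and lie in $|y|<a$, and the projections of their halves cover $\RR$. Insert $\cF$ in each of them. The disks coming from layer $0$ are called \emph{terminal}. Insert $\cF$ in all the other new disks, and continue indefinitely.

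A terminal disk of generation $k\geq1$ has radius $r_0\eps^k$. The layers of its ancestors form a word of length $k-1$ in the letters $1,\ldots,M$. Enumerate all words in order of length, and let $\cD_n$ consist of the terminal disks with the $n$th word. Then (ii) holds, and every vertical line meets $\frac12D$ for some $D\in\cD_n$. If $\cD_n$ has generation $k$, then $n\geq M^{k-2}$, so
\begin{equation}\label{eq:generation}
(\eps\omega)^k\geq M^{-k/\alpha}\geq M^{-2/\alpha}n^{-1/\alpha}.
\end{equation}

Remove the terminal disks of generations at most $m$ from the strip $|y|<2a$. In the remaining domain, let $V_m$ be the harmonic function of size $O(e^x)$ that equals $e^x\sin a$ on the edges and $0$ on the disks. The width of the strip is less than $\pi$. Hence $V_m$ exists, is unique by the Phragm\'en--Lindel\"of principle, and satisfies
\[
e^x\bigl(\sin(|y|-a)\bigr)^+\leq V_m\leq e^x\cos y\,\frac{\sin a}{\cos2a}\leq e^x.
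\]
Extend $V_m$ by zero to the disks and by $e^x\sin(|y|-a)$ to $2a\leq|y|<\pi+a$. The lower bound shows that the extension is subharmonic across the edges. The $V_m$ decrease to a subharmonic function $V\geq0$ that vanishes on all terminal disks and satisfies $V(\zeta+\ell)=e^\ell V(\zeta)$.

Each $V_m$ is at least the solution obtained by removing the disks of generation $0$ instead. By positivity and periodicity, this solution is at least $c_0e^x$ on the boundaries of their triples, for some $c_0>0$. The argument of Lemma~\ref{lem:insert} now gives, by induction on $k$,
\begin{equation}\label{eq:circle-lower}
V\geq c_1e^{\re\zeta_D}\omega^k\quad\text{on }\partial(3D)
\end{equation}
for every disk $D$ of generation $k$, where $\zeta_D$ is its center and $c_1>0$ is fixed. The same comparisons show that $V>0$ except on the terminal disks and on the set of points lying in disks of every generation. The latter set has area zero, because the area in one period decreases by a factor of at least $9$ in each generation.

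Let $D$ be terminal, of generation $k$ and radius $r_D$, and put $b_D=\frac12c_1e^{\re\zeta_D}\omega^k$. Since $V$ is harmonic between $\partial D$ and $\partial(3D)$, \eqref{eq:circle-lower} gives $V\geq b_D\log(|\zeta-\zeta_D|/r_D)$ there. So we preserve subharmonicity if we replace $V$ in $D$ by
\[
b_D\max\bigl\{\log(|\zeta-\zeta_D|/r_D),\,-1\bigr\}.
\]
Let $v$ be the result of making all these replacements. It is a decreasing limit of subharmonic functions. It satisfies (iii), and also (i) if $c_1$ is taken small enough.

A vertical line meeting $\frac12D$ cuts $\frac34D$ in a chord of length at least $r_D$, on which $v^-\geq b_D\log(4/3)$. Together with \eqref{eq:generation}, this proves (iv).
\end{proof}

\section{From subharmonic functions to entire functions}\label{sec:entire}

We use two approximation theorems. The first is due to H\"ormander \cite[Theorem~4.4.2]{Hor90}: if $\varphi$ is subharmonic in $\CC$ and $\int|g|^2e^{-\varphi}\dd A<\infty$, then $\bar\partial w=g$ has a solution with $\int|w|^2e^{-\varphi}(1+|z|^2)^{-2}\dd A<\infty$. The second is due to Yulmukhametov \cite{Yul85}: if $u$ is subharmonic of finite order in $\CC$, there is an entire function $F$ with $\log|F|=u+O(\log|z|)$ as $z\to\infty$ outside a union of disks with finite sum of radii. A weighted $\bar\partial$ estimate is also used to produce a deficient value in \cite{EZ26}.

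\begin{prop}\label{prop:realize}
Let $\rho>0$ and $\lambda>1$. Let $u$ be a locally bounded subharmonic function in $\CC$ with $u(\lambda z)=\lambda^\rho u(z)$ and $u\neq0$ almost everywhere. Suppose that $\{u<0\}$ is the disjoint union of open sets $L_n=\lambda L_n$, and let $a_n\in\CC$ be distinct. Suppose that there is $\chi\in C^\infty(\CC)$ such that
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=2.4em]
\item $|\chi|+|\nabla\chi|\leq C(1+|z|)$, and $\nabla\chi=0$ on $\{u<0\}$ outside a compact set;
\item $\chi=a_n$ on $L_n$ outside a compact set depending on $n$.
\end{enumerate}
If
\[
0<\delta_n\leq d_n:=\inf_{r>0}\frac{\cM(r,u^-\one_{L_n})}{\cM(r,u^+)}
\]
for all $n$, then there is an entire function $f$ of order $\rho$ with $\delta(a_n,f)=\delta_n$ and with no other finite deficient values.
\end{prop}

\begin{proof}
Multiplying $u$ on each $L_n$ by a constant in $[0,1]$ preserves subharmonicity. Indeed, the new function is upper semicontinuous, is subharmonic on $\{u<0\}$, is at least $u$ everywhere, and equals $u$ on $\{u\geq0\}$. Using the constants $\delta_n/d_n$, we may assume that $\delta_n=d_n$. For the same reason, the functions
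\[
u_a=\begin{cases}
u^+-u^-\one_{L_n},&a=a_n,\\
u^+,&a\notin\{a_1,a_2,\ldots\},
\end{cases}
\]
are subharmonic.

By (i), H\"ormander's theorem applies with $\varphi=2u+3\log(1+|z|^2)$. It gives an entire function $f_0=\chi-w$ with
\begin{equation}\label{eq:hormander}
\int_\CC|w|^2e^{-2u}(1+|z|^2)^{-5}\dd A<\infty.
\end{equation}
The mean value inequality shows that $\log^+|f_0|\leq C(1+|z|^\rho)$. Put $T_j=\lambda^{j\rho}$. By \eqref{eq:hormander}, the series $\sum_j\lambda^{-9j}|w(\lambda^jz)|^2e^{-2T_ju(z)}$ is locally integrable. Hence
\begin{equation}\label{eq:w-upper}
\limsup_{j\to\infty}T_j^{-1}\log|w(\lambda^jz)|\leq u(z)\quad\text{for almost every }z.
\end{equation}

Let $F$ be given by Yulmukhametov's theorem. The exceptional set has finite area, and it misses some circle $|z|=r'$ with $r\leq r'\leq2r$ for every large $r$. By the maximum principle and the Borel--Cantelli lemma, $\log^+|F|\leq C(1+|z|^\rho)$ and
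\begin{equation}\label{eq:F-limit}
T_j^{-1}\log|F(\lambda^jz)|\to u(z)\quad\text{for almost every }z.
\end{equation}

For fixed $a$ and $z$, the set of $\xi\in\DD$ with
\[
|f_0(\lambda^jz)+\xi F(\lambda^jz)-a|<j^{-1}|F(\lambda^jz)|
\]
has area at most $\pi j^{-2}$. By the Borel--Cantelli lemma and Fubini's theorem, we can choose $\xi$ so that, for all $a\in\{0,a_1,a_2,\ldots\}$ and almost every $z$, this inequality holds for only finitely many $j$. Put $f=f_0+\xi F$.

Combining this choice with \eqref{eq:w-upper}, \eqref{eq:F-limit}, and (ii), we find that $T_j^{-1}\log|f(\lambda^jz)|\to u(z)$ almost everywhere on $\{u>0\}$, and that $T_j^{-1}\log|f(\lambda^jz)-a_n|\to u(z)$ almost everywhere on $L_n$. These sets cover almost all of $\CC$. It follows that, for every $a\in\CC$,
\[
T_j^{-1}\log|f(\lambda^jz)-a|\to u_a(z)
\]
almost everywhere. The functions on the left are subharmonic and locally uniformly bounded above, so the convergence also holds in $L^1_{\mathrm{loc}}$. Uniform convergence of the circular means for $1\leq r\leq\lambda$ gives
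\[
T(r,f)=\cM(r,u^+)+o(r^\rho),\qquad m(r,a;f)=\cM(r,u_a^-)+o(r^\rho).
\]
Here $\cM(r,u^+)$ is comparable to $r^\rho$, and $\cM(r,u_a^-)/\cM(r,u^+)$ is invariant under $r\mapsto\lambda r$. The proposition follows.
\end{proof}

\section{Proof of the main theorems}\label{sec:main-proof}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
We may assume that $\alpha<1$. Let $\mu$ be the lower order of $f$, and let $\delta_n$ be the deficiencies at its finite deficient values $a_n$. There is a sequence $R_k\to\infty$ with
\[
T(64R_k,f)\leq64^{\mu+1}T(R_k,f),
\]
since otherwise the lower order would be at least $\mu+1$. The functions
\[
\log|f(R_kz)-a_n|/T(R_k,f)
\]
are therefore bounded above in $D(0,32)$ by $3\cdot64^{\mu+1}+o(1)$. By Jensen's formula, their mean over any fixed circle centered at $0$ is at least $-o(1)$. Along a diagonal subsequence they converge in $L^1_{\mathrm{loc}}$ to subharmonic functions $v_n$ with $v_n(0)\geq0$.

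The function $U=v_n^+$ is independent of $n$, and $U\leq3\cdot64^{\mu+1}$. Since $f$ cannot be close to two values at once, $\max(v_m,v_n)\geq0$ for $m\neq n$. Thus the open sets $\Omega_n=\{v_n<0\}$ are disjoint. The monotonicity of $T(r,f)$ and the definition of deficiency give
\begin{equation}\label{eq:every-circle}
\cM(r,v_n^-)\geq\delta_n,\qquad1\leq r\leq2.
\end{equation}

Fix $n$. For $z\in\Omega_n$ with $1\leq|z|\leq2$, let $d(z)\leq2$ be the distance from $z$ to $\{v_n\geq0\}$. By Vitali's covering lemma, there are disjoint disks $D_j=D(z_j,r_j)$, with $r_j=d(z_j)/2$, such that the disks $5D_j$ cover all these points. Choose $p_j$ with $v_n(p_j)\geq0$ and $|p_j-z_j|=2r_j$. Then $5D_j\subset D(p_j,7r_j)\subset9D_j$, and the sub-mean inequality at $p_j$ gives
\[
\int_{5D_j}v_n^-\dd A\leq\int_{D(p_j,7r_j)}U\dd A\leq Cr_j^2\sup_{9D_j}U.
\]
The circles $|z|=r$ meeting $5D_j$ have radii in an interval of length at most $10r_j$. By \eqref{eq:every-circle}, the subadditivity of $x^\alpha$, and H\"older's inequality,
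\[
\delta_n^\alpha\leq\sum_j\int_1^2\cM(r,v_n^-\one_{5D_j})^\alpha\dd r
\leq C\sum_jr_j^{1-\alpha}\Bigl(\int_{5D_j}v_n^-\dd A\Bigr)^\alpha
\leq C\sum_jr_j^{1+\alpha}\Bigl(\sup_{9D_j}U\Bigr)^\alpha.
\]

The disks obtained for all $n$ together are disjoint, they lie in $D(0,3)$, and $U$ vanishes on them. Since $\alpha>\alpha_*$, the pair $t=1+\alpha$, $q=\alpha$ satisfies \eqref{eq:tq}. Applying Proposition~\ref{prop:packing} to $U(3z)/(3\cdot64^{\mu+1})$, we obtain $\sum\delta_n^\alpha\leq C(\alpha,\mu)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:inverse}]
Arrange the $\delta_n$ in nonincreasing order. Then $\delta_n\leq Cn^{-1/\alpha}$.

(a) Choose $\beta\in(\alpha,\alpha_*)$. Let $v$, $\cD_n$, $\ell$, and $c$ be given by Proposition~\ref{prop:strip} with exponent $\beta$ and $a=1/2$. Choose $\eta>0$, then $n_0\geq1$, such that
\[
(1+3\eta)\sum_n\delta_n<1-\eta,
\qquad
\delta_n\leq\frac{c\eta\,n^{-1/\beta}}{2(1+3\eta)}\quad(n>n_0).
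\]
Take an integer $k$ so large that $p=\lceil\eta k\rceil$ satisfies $5p\leq6\eta k$ and there are integers $k_n\geq(1+3\eta)k\delta_n$, $1\leq n\leq n_0$, with sum $k-p$.

In the coordinate $\zeta=k\log z$, the punctured plane consists of $k$ horizontal strips of width $2\pi$. Translate each of them to $|y|\leq\pi$. On $k-p$ strips put $u=-e^x\cos y$. On the other $p$ strips put
\[
u=\begin{cases}
v,&|y|\leq1,\\
\max(v,-e^x\cos y),&1\leq|y|\leq\pi.
\end{cases}
\]
The two formulas agree near $|y|=1$, and $u=-e^x\cos y$ near the edges of every strip. Since $|u|\leq|z|^k$, the function $u$ extends subharmonically to $\CC$. It is nonzero almost everywhere, and $u(\lambda z)=\lambda^ku(z)$ with $\lambda=e^{\ell/k}$.

For $n\leq n_0$, let $L_n$ consist of the bands $|y|<\pi/2$ in $k_n$ strips of the first kind, each strip being used once. For $n>n_0$, let $L_n$ consist of the interiors of the disks of $\cD_{n-n_0}$ in all $p$ strips of the second kind. On a vertical line, $\int u^+\dd y$ equals $2e^x$ in a strip of the first kind and is at most $2\pi e^x$ in one of the second kind. The total is at most $(2k+5p)e^x\leq2k(1+3\eta)e^x$. Each band contributes $2e^x$ to $\int u^-\dd y$. Hence
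\[
d_n\geq\frac{2k_n}{2k(1+3\eta)}\geq\delta_n\quad(n\leq n_0),
\qquad
d_n\geq\frac{pc\,n^{-1/\beta}}{2k(1+3\eta)}\geq\delta_n\quad(n>n_0).
\]

It remains to construct $\chi$. For each band, take a smooth function of $y$ equal to $1$ on the band and to $0$ for $|y|\geq3$, and cut it off near $z=0$. For each disk $D$, take a smooth function equal to $1$ on $D$ and supported in $2D$. By periodicity, we can arrange that the functions belonging to $L_n$ take values in $[0,1]$ and have gradients at most $C_n/|z|$ in the variable $z$. For $n>n_0$, keep only those supported in $|z|>n+|a_n|(1+C_n)$. Multiply the functions belonging to $L_n$ by $a_n$ and add them all. The supports are disjoint and locally finite, and the sum $\chi$ satisfies (i) and (ii) of Proposition~\ref{prop:realize}. That proposition gives the required function, of order $k$.

(b) Suppose first that $1/2<\rho\leq1$. Apply Proposition~\ref{prop:strip} with exponent $\alpha$ and $a=\min\{1/2,\pi\rho-\pi/2\}$. Put $u(z)=v(\rho\log z)$ for $|\arg z|\leq\pi$. Since $\pi/2\leq\pi\rho-a<\pi$, the function $\sin(|y|-a)$ is positive at $|y|=\pi\rho$ and has nonpositive derivative in $|y|$ there. So $u$ is subharmonic across the negative axis, and hence in $\CC$. Let $L_n$ correspond to the interiors of the disks of $\cD_n$, and construct $\chi$ as in (a). Then $d_n\geq c'n^{-1/\alpha}\geq c\,\delta_n$ for suitable $c',c>0$, and Proposition~\ref{prop:realize} applies.

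For $\rho>1$, construct $f$ of order $\rho/k$ with $k=\lceil\rho\rceil$. The function $f(z^k)$ has order $\rho$ and the same deficiencies.
\end{proof}

\section{Further remarks}\label{sec:further-remarks}

The restriction in Theorem~\ref{thm:upper} arises because a deficient value must be approached on every large circle. Nevanlinna's proximity function for the upper half-plane $\HH$ averages over radii instead:
\begin{align*}
m_\HH(r,f)={}&\frac1\pi\int_1^r\Bigl(\frac1{t^2}-\frac1{r^2}\Bigr)\bigl(\log^+|f(t)|+\log^+|f(-t)|\bigr)\dd t\\
&+\frac2{\pi r}\int_0^\pi\log^+|f(re^{i\theta})|\sin\theta\dd\theta.
\end{align*}
For entire $f$ this is the half-plane characteristic. When it is unbounded, put
\[
\delta_\HH(a,f)=\liminf_{r\to\infty}\frac{m_\HH(r,1/(f-a))}{m_\HH(r,f)}.
\]
For $f$ of finite order, Nevanlinna \cite{Nev25} proved that $\sum_{a\in\CC}\delta_\HH(a,f)\leq1$. We record, for comparison, that no rate of decay accompanies this relation.

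\begin{prop}\label{prop:half-plane}
If $a_n\in\CC$ are distinct, $\delta_n>0$, and $\sum\delta_n=1$, then there is an entire function $f$ of exponential type with $\delta_\HH(a_n,f)=\delta_n$ for all $n$.
\end{prop}

\begin{proof}
For $z=re^{i\theta}$ with $|\theta|\leq\pi$, put $\tau=\log r+|\theta|$ and
\[
u(z)=re^{-|\theta|}\cos\tau+C(\operatorname{Im}z)^-.
\]
The first term is $\re z^{1+i}$ in $\HH$, extended by symmetry. Thus $u$ is Lipschitz, and it is subharmonic if $C$ is large.

Choose complex numbers $c_k$, $k\geq1$, with $|c_k|\leq k$, such that $\{k:c_k=a_n\}$ has density $\delta_n$ for each $n$. Let $\chi$ be the continuous function of $\tau$ that vanishes for $\tau\leq\pi+2$, equals $c_k$ for $|\tau-(2k+1)\pi|\leq2$, and is linear in between. Its gradient is bounded and is supported in $\{u\geq0\}$. H\"ormander's theorem gives an entire function $f=\chi-w$ satisfying \eqref{eq:hormander}. By the mean value inequality on unit disks, for large $|z|$,
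\[
\log^+|f|\leq u^++O(\log|z|),
\]
and
\[
\log|f-c_k|\leq u+O(\log|z|)\quad\text{where }|\tau-(2k+1)\pi|\leq\pi/2.
\]
On each half of the real axis, a period of $\tau$ contributes the same amount to $\int u^+t^{-2}\dd t$ as to $\int u^-t^{-2}\dd t$. Hence, for one constant $\gamma>0$,
\[
m_\HH(r,f)\leq\gamma\log r+O(1),
\qquad
m_\HH(r,1/(f-a_n))\geq(\delta_n\gamma+o(1))\log r.
\]
By the first main theorem in $\HH$, the characteristic is unbounded. So $\delta_\HH(a_n,f)\geq\delta_n$, and Nevanlinna's relation forces equality.
\end{proof}

In the plane, the elementary bound $B(t)\leq t/2$ for $0\leq t\leq2$ turns \eqref{eq:critical} into $\alpha_*\leq1/3$. Weitsman's exponent thus corresponds to the area theorem. The values $B(t)=t^2/4$ that Kraetzer \cite{Kra96} proposed on numerical grounds would give $\alpha_*=3-2\sqrt2\approx0.1716$. We neither use nor claim that formula.

Finally, Theorems~\ref{thm:upper} and \ref{thm:inverse} show that the supremum of the exponents of convergence of deficiency sequences equals $\alpha_*$ for each fixed order $\rho>1/2$. They do not show whether $\sum\delta(a,f)^{\alpha_*}$ must converge.

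\end{document}
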